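# Quantile Processes for Semiparametric Regression in Proportional Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract:** Limit theorems for the quantile regression process (QRP) have required the number of fitted regressors to be negligible relative to the sample size. We prove weak convergence for slopes of the ordinary, unsmoothed and unpenalized QRP when this ratio is any constant in $(0,1)$. The design combines an arbitrary series part with proportionally many independent sub-Gaussian covariates that have constant quantile effects. For heteroscedastic partial linear models with $o(n)$ series terms we identify the limit. It is not a rescaled Brownian bridge: locally it is a fractional Brownian motion with Hurst index $2/3$, for every aspect ratio and every admissible error law. Applications include simultaneous confidence bands without density estimation, a formula for the blurring of heterogeneous effects, and the limiting probability of quantile crossing. The main tool is a uniform Bahadur representation in which regression rank scores replace the usual indicator functions.

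**MSC subject classifications:** Primary 62G20, 60F17; secondary 62G08, 60G22.
**Keywords and phrases:** Bahadur representation, fractional Brownian motion, proportional asymptotics, quantile regression process, regression rank scores.

## 1. Introduction

Confidence bands for quantile effects, and tests of whether an effect varies with the quantile level (Koenker and Xiao, 2002), require the law of an estimated coefficient as a function of the level $\tau$. In fixed dimension this law is built from a Brownian bridge.

Chao, Volgushev and Cheng (2017) extended weak convergence to series and partial linear models. With $m$ regressors of norm at most $\xi_m$, their general result assumes $m^3\xi_m^2(\log n)^3=o(n)$. For B-splines they assume $m^2(\log n)^6=o(n)$. Belloni et al. (2019) obtain Gaussian couplings, and Cattaneo, Feng and Shigida (2024) weaken the growth conditions for partitioning bases. In all these results the dimension is $o(n)$ and the Brownian bridge persists.

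When the dimension is proportional to $n$, the risk of an M-estimator is determined by a system of scalar equations (El Karoui et al., 2013; Donoho and Montanari, 2016; Thrampoulidis et al., 2018). Bai et al. (2021) and Gibbs et al. (2025) study quantile regression at a single level. Zhou et al. (2020) treat finitely many penalized quantile fits under Gaussian designs. The normality results of Lei et al. (2018), Bellec et al. (2022) and Louart (2026) need a loss with Lipschitz derivative. We know of no process limit in $\tau$ in this regime, even for Gaussian data.

We study the model

$$Y=X\beta+Z\gamma+e,\tag{1.1}$$

where $X$ is an $n\times p$ random matrix with $p\asymp n$, and $Z$ is an $n\times m$ matrix of series terms or other controls. There are four contributions.

1. **Weak convergence up to the full dimension.** The slope processes are asymptotically Gaussian at rate $\sqrt n$ for $m+p\le(1-\delta)n$ (Theorem 2.1). No eigenvalue, leverage or locality condition is placed on $Z$, and the series approximation error need not vanish. For least squares, a many-regressor theory is due to Cattaneo, Jansson and Newey (2018).

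2. **A different limit process.** In partial linear models the limiting covariance solves a scalar fixed point equation (Theorem 3.2). Increments have variance of order $|\tau-\tau'|^{4/3}$, in place of the classical $|\tau-\tau'|$ (Theorem 3.3).

3. **Consequences for inference.** We give asymptotically exact simultaneous bands. We also show that quantile regression blurs a heterogeneous coefficient curve, and that fitted quantiles at nearby levels cross with probability close to one half.

4. **A Bahadur representation without a Hessian.** The check loss has no curvature, and the fit interpolates a positive fraction of the data. We obtain the representation (Theorem 5.2) by conditioning the profile objective on a continuum of shifted error vectors.

Sections 2 and 3 state the limit theorems, Section 4 the applications, and Section 5 the Bahadur representation. The proofs are in the appendix.

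**Notation.** Fix $\mathcal T=[\tau_0,1-\tau_0]$ with $0<\tau_0<1/2$. Let $\rho_\tau(u)=u(\tau-\mathbf 1\{u\le0\})$, and let $[u]_\tau$ be the point of $[\tau-1,\tau]$ nearest to $u$. The $j$-th column of $X$ is $X_j$, and $X_{-j}$ is $X$ without that column. The Euclidean norm is $\|\cdot\|$. Positive constants $c,C$ do not depend on $n$ and may change between lines.

## 2. Weak Convergence Results

Let $(\widehat\beta(\tau),\widehat\gamma(\tau))$ be any minimizer over $(v,w)$ of $\sum_i\rho_\tau(Y_i-(Xv)_i-(Zw)_i)$. The distributions may depend on $n$, but the constants $\delta,M>0$ below are fixed.

(A1) $Z$ is deterministic, $p\ge\delta n$, and $m+p\le(1-\delta)n$.

(A2) The $X_{ij}$ are independent, with mean zero, variance one and $\mathbb E\exp(X_{ij}^2/M)\le2$.

(A3) The $e_i$ are independent of each other and of $X$, and $n^{-1}\sum_i\mathbb E|e_i|^3\le M$. Each $e_i$ has a positive density $f_i$ whose score $s_i=-f_i'/f_i$ is $M$-Lipschitz.

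A random $Z$ is handled by conditioning. The errors need not be centered or identically distributed, so they can absorb approximation error and heteroscedasticity in the controls. Condition (A3) covers Gaussian and logistic errors, and Student errors with more than three degrees of freedom.

**Theorem 2.1.** *Assume (A1)–(A3). There are deterministic functions $H_n$ on $\mathcal T^2$, not depending on the law of $X$, with the following properties.*

*(i) For large $n$, $c\le H_n(\tau,\tau)\le C$. Every subsequence of $(H_n)$ has a uniformly convergent subsequence.*

*(ii) Along any subsequence on which $H_n\to H$ pointwise, for fixed $k$ and distinct indices $j_1,\dots,j_k$, which may depend on $n$,*

$$\Big(\sqrt n\{\widehat\beta_{j_l}(\cdot)-\beta_{j_l}\}\Big)_{l\le k}\rightsquigarrow(\mathbb G_1,\dots,\mathbb G_k)\quad\text{in }(\ell^\infty(\mathcal T))^k.\tag{2.1}$$

*The $\mathbb G_l$ are independent copies of a centered Gaussian process $\mathbb G$ with covariance $H$ and continuous paths.*

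The proof is in Section B.1.

**Remark 2.2.** Adding linear combinations of the columns of $Z$ to the covariates leaves $\widehat\beta$ unchanged. If the rows of $X$ are $N(0,\Sigma)$, a linear change of coordinates gives the limit $\mathbb G$ for every normalized contrast $\sqrt n\,u^\top(\widehat\beta-\beta)/(u^\top\Sigma^{-1}u)^{1/2}$.

**Remark 2.3.** The effect of $X$ is constant in $\tau$, which is the null hypothesis of location shift tests. Corollary 4.2 treats local departures. Covariates with strongly heterogeneous effects may be placed in $Z$, but we prove no limit law for their coefficients. The case of bounded $p$ with $m\asymp n$ is covered only after $\lceil\delta n\rceil$ columns of artificial noise are added to $X$.

## 3. The Limit Process for Partial Linear Models

Take $Y=X\beta+e$ under (A2) and the following conditions.

(B1) The pairs $(W_i,e_i)$ are i.i.d. copies of a fixed pair $(W,\varepsilon)$, independent of $X$. Given $W=w$, the error $\varepsilon$ has a positive density with $M$-Lipschitz score $s(\cdot|w)$, and $\mathbb E[|\varepsilon|^3|W=w]\le M$.

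(B2) $p/n\to\kappa\in(0,1)$ and $m=o(n)$. The rows of $Z$ are $z_m(W_i)^\top$, where $\inf_\gamma\mathbb E\{\mu(W)-z_m(W)^\top\gamma\}^2\to0$ for every bounded measurable $\mu$.

The conditional quantile function is then $Q(x,w;\tau)=x^\top\beta+h(w;\tau)$, where $h(w;\cdot)$ is the quantile function of $\varepsilon$ given $W=w$. No smoothness in $w$ is assumed. Constant $W$ gives the linear model with intercept.

Let $G\sim N(0,1)$ be independent of $(W,\varepsilon)$. For a function $\mu$ and numbers $r,b>0$, put

$$\psi(W,\varepsilon,G)=\Big[\frac{\varepsilon-\mu(W)-rG}{b}\Big]_\tau,\qquad I=\{\tau-1<\psi<\tau\},$$

and consider the system

$$\mathbb E[\psi|W]=0,\qquad P(I)=\kappa,\qquad b^2\,\mathbb E\psi^2=\kappa r^2.\tag{3.1}$$

For constant $W$ this is the known single-level system (see Bai et al., 2021). Objects attached to its solution carry the subscript $\tau$. Set $\varphi_\tau=\psi_\tau/\|\psi_\tau\|_{L^2}$. For jointly normal standard variables $G,G'$ with correlation $\varrho$, independent of $(W,\varepsilon)$, define

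$$T_{\tau\tau'}(\varrho)=\mathbb E[\varphi_\tau(W,\varepsilon,G)\,\varphi_{\tau'}(W,\varepsilon,G')].$$

**Proposition 3.1.** *The system (3.1) has a unique solution. The maps $\tau\mapsto r_\tau,b_\tau$ and $\tau\mapsto\mu_\tau,\varphi_\tau\in L^2$ are continuously differentiable, and $\dot\varphi_\tau\ne0$. The map $T_{\tau\tau'}$ has a unique fixed point $\varrho(\tau,\tau')$ in $[0,1]$, and its iterates starting from $0$ converge to it.*

**Theorem 3.2.** *Under (A2), (B1) and (B2), the convergence (2.1) holds along the full sequence, with*

$$H(\tau,\tau')=\kappa^{-1}r_\tau r_{\tau'}\,\varrho(\tau,\tau').\tag{3.2}$$

**Theorem 3.3.** *Let $\mathbb G$ have covariance (3.2). Let $q_\tau$ be the sum of the values of the density of $\varepsilon-\mu_\tau(W)-r_\tau G$ at $(\tau-1)b_\tau$ and $\tau b_\tau$. As $\tau',\tau''\to\tau$ with $\tau'\neq\tau''$,*

$$\frac{\mathbb E\{\mathbb G(\tau')-\mathbb G(\tau'')\}^2}{|\tau'-\tau''|^{4/3}}\to C_\tau:=\frac{2r_\tau^2}{\kappa}\Big(\frac{3\sqrt\pi\,\kappa\,\|\dot\varphi_\tau\|_{L^2}^2}{4r_\tau q_\tau}\Big)^{2/3}\in(0,\infty).\tag{3.3}$$

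*The paths of $\mathbb G$ are Hölder continuous of every order below $2/3$. For interior $\tau$, as $t\downarrow0$, the process*

$$u\mapsto C_\tau^{-1/2}t^{-2/3}\{\mathbb G(\tau+tu)-\mathbb G(\tau)\}$$

*converges weakly, on compact intervals, to standard fractional Brownian motion with Hurst index $2/3$.*

These results are proved in Sections B.2–B.4. In particular, $\mathbb G$ has smoother paths than a Brownian bridge. Correcting the variance at each level therefore does not repair the classical process approximation.

**Remark 3.4.** The event $I_\tau$ represents the interpolated observations. The equation $P(I_\tau)=\kappa$ makes the graph of $T_{\tau\tau}$ tangent to the diagonal at $1$, with a gap of order $(1-\varrho)^{3/2}$. Changing the level by $t$ lowers the map by order $t^2$, so $1-\varrho\asymp t^{4/3}$. Pintelas (2026) identified this criticality for quantile fits on overlapping samples, and derived from it a cube-root law for cross-validation. Fixed point equations for the correlation of two fits also appear in Bellec and Koriyama (2024).

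## 4. Applications of the Limit Theorems

The first application avoids estimating $H$. Append a fixed number $N$ of independent standard normal columns to $X$, and fit the enlarged model. Artificial covariates were used to tune variable selection by Wu et al. (2007).

**Corollary 4.1** (Simultaneous bands). *Assume (A1)–(A3). Let $\widehat c$ be the $k$-th largest of the numbers $\sup_{\tau\in\mathcal T}|\widehat\beta_{p+l}(\tau)|$, $l\le N$. Then*

$$P\big(|\widehat\beta_1(\tau)-\beta_1|\le\widehat c\ \text{ for all }\tau\in\mathcal T\big)\to1-\frac{k}{N+1}.$$

Next, let $\mathsf R=F(\varepsilon|W)$ be the conditional rank of the error, with sample copies $\mathsf R_i$, and let $d\in C^2[0,1]$. Adding $n^{-1/2}X_{i1}d(\mathsf R_i)$ to $Y_i$ gives the first covariate the coefficient curve $\beta_1+n^{-1/2}d(\tau)$, on the range $|x_1|\le c\sqrt n$.

**Corollary 4.2** (Blurring of heterogeneous effects). *In the setting of Theorem 3.2 with this modification,*

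$$\sqrt n\{\widehat\beta_1(\tau)-\beta_1\}\rightsquigarrow\mathbb G(\tau)+\mathbb E[d(\mathsf R)\,|\,I_\tau]\quad\text{in }\ell^\infty(\mathcal T).$$

Thus the estimator is centered at the average of $d$ over the interpolated observations. In general this differs from $d(\tau)$.

**Corollary 4.3** (Quantile crossing). *In the setting of Theorem 3.2, let $W$ be constant and let $Z$ be the intercept. Let $x_0$ be independent of the data, with coordinates as in (A2), and put $\widehat Q(x_0;\tau)=x_0^\top\widehat\beta(\tau)+\widehat\gamma(\tau)$. The finite-dimensional laws of $\widehat Q(x_0;\tau)-x_0^\top\beta$ converge to those of $\mu_\tau+\sqrt\kappa\,\mathbb G(\tau)$. Consequently,*

$$\lim_{n\to\infty}P\{\widehat Q(x_0;\tau+t)<\widehat Q(x_0;\tau)\}=\tfrac12+O(t^{1/3})\quad\text{as }t\downarrow0.$$

The three corollaries are proved in Section B.5.

## 5. Bahadur Representation

The centered regression rank scores (Gutenbrunner and Jurečková, 1992) are the dual solutions

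$$\widehat a(\tau)\in\operatorname{argmax}\{e^\top a:\ a\in[\tau-1,\tau]^n,\ X^\top a=0,\ Z^\top a=0\}.$$

Define $\widehat a^{(j)}(\tau)$ in the same way with $X_{-j}$ in place of $X$, choosing it as a function of $(e,X_{-j})$. Write $s(y)=(s_i(y_i))_{i\le n}$ and $s=s(e)$.

**Proposition 5.1.** *Assume (A1)–(A3). There are deterministic functions $D_n$ and $K_n$, not depending on the law of $X$, with $D_n(\tau),K_n(\tau,\tau)\in[c,C]$ for large $n$. With probability tending to one, for all $\tau,\tau'\in\mathcal T$,*

$$n^{-1/2}\|\widehat a(\tau)-\widehat a(\tau')\|\le C\big(|\tau-\tau'|^{1/4}+n^{-1/28}\big),\tag{5.1}$$

$$|n^{-1}s^\top\widehat a(\tau)-D_n(\tau)|+|n^{-1}\widehat a(\tau)^\top\widehat a(\tau')-K_n(\tau,\tau')|\le Cn^{-1/56}.\tag{5.2}$$

**Theorem 5.2.** *Assume (A1)–(A3), and put $S_j(\tau)=n^{-1/2}X_j^\top\widehat a^{(j)}(\tau)$. Then*

$$\max_{j\le p}\ \sup_{\tau\in\mathcal T}\Big|\sqrt n\{\widehat\beta_j(\tau)-\beta_j\}-\frac{S_j(\tau)}{D_n(\tau)}\Big|=O_P(n^{-1/120}).$$

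Both results are proved in Appendix A. The exponents are not optimized. In Theorem 2.1 we take $H_n(\tau,\tau')=K_n(\tau,\tau')/\{D_n(\tau)D_n(\tau')\}$.

# APPENDIX A: Proofs for the Bahadur Representation

## A.1. Preliminaries

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-q})$ for every $q$. We write $\xi\prec\zeta$, or $\xi=O_\prec(\zeta)$, if $|\xi|\le n^\alpha\zeta$ w.o.p. for every $\alpha>0$. All bounds are uniform in $Z$, the laws and the other parameters, so polynomially many can be combined. Set

$$L=(\log n)^2,\qquad\omega=n^{-1/28},\qquad B=[-L/\sqrt n,L/\sqrt n]^p,$$

$$A_\tau=\{a\in[\tau-1,\tau]^n:Z^\top a=0\}.$$

Let $\mathcal T_n$ be a grid in $\mathcal T$ of mesh $n^{-2}$. By equivariance, take $\beta=0$ and $\gamma=0$.

We make two changes to the law of the data, each of total variation $o(1)$.

* Multiply $f_i(y)$ by $\exp\{-(|y|-n^{2/5})_+^2\}$ and renormalize. This costs $O(n^{-1/5})$ and preserves (A3) with a larger $M$. Now $\max_i|e_i|\le2n^{2/5}$ w.o.p. Bernstein's inequality then gives $\|e\|\le C\sqrt n$ w.o.p., and $\mathbb E\|e\|^q\le C_qn^{q/2}$ for all $q$.
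* Truncate $X_{ij}$ at $\log n$. Restore its first two moments by replacing it, with probability $e^{-c(\log n)^2}$, by a bounded two-point variable. We may thus assume $|X_{ij}|\le\log n$.

Integrating $f_i(y-t)\ge f_i(y)\exp\{ts_i(y)-Mt^2/2\}$ over $y$ gives $\mathbb Ee^{ts_i(e_i)}\le e^{Mt^2/2}$. Hence $\|s\|\le C\sqrt n$ and $\|s\|_\infty\le\log n$ w.o.p.

We use three standard tools. Below, $\mathbf G,g,g',z$ are independent standard Gaussian arrays of the appropriate sizes.

(T1) Let $\Xi$ be a function of independent variables $\xi_k$ that is $c_k$-Lipschitz in $\xi_k$. For $q\ge2$,
$$\|\Xi-\mathbb E\Xi\|_{L^q}\le C_q\Big\|\Big(\sum_kc_k^2\xi_k^2\Big)^{1/2}\Big\|_{L^q}.$$
This is Burkholder's inequality applied to the Doob martingale.

(T2) (Gordon, 1988.) For $u,v$ ranging over compact sets and continuous $\chi$,
$$\mathbb E\min_u\max_v\{u^\top\mathbf Gv+z\|u\|\|v\|+\chi(u,v)\}\ge\mathbb E\min_u\max_v\{\|v\|g^\top u+\|u\|g'^\top v+\chi(u,v)\}.$$

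(T3) (Talagrand, 1995.) A convex $\lambda$-Lipschitz function on $[-K,K]^n$ of independent variables deviates from its median by more than $tK\lambda$ with probability at most $4e^{-ct^2}$.

## A.2. Stability of the Dual Problem

For $r\ge0$ define

$$\Psi_r(a)=(e-rg)^\top a-r\sqrt p\,\|a\|,\qquad\Lambda_\tau(r)=\mathbb E\max_{A_\tau}\Psi_r,\qquad\Lambda_\tau^*=\inf_{r\ge0}\Lambda_\tau(r).$$

**Lemma A.1.** *The infimum is attained at some $r^*\in[c,R]$, where $R$ is a constant. Let $a^*$ maximize $\Psi_{r^*}$ on $A_\tau$. Then $\Lambda^*_\tau$, $\mathbb E\|a^*\|^2$ and $\mathbb Es^\top a^*$ lie in $[cn,Cn]$. For $V(a)=\|a\|^2$ or $V(a)=s^\top a$, and $|\theta|\le1$,*

$$\mathbb E\max_{A_\tau}(\Psi_{r^*}+\theta V)\le\Lambda^*_\tau+\theta\,\mathbb EV(a^*)+C\theta^2n+1.\tag{A.1}$$

**Proof.** *Step 1: $\Lambda_\tau(r)\ge crn$.* Let $\Pi$ project onto $\ker Z^\top$, which has dimension $n'\ge p+\delta n$. Šidák's inequality gives

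$$P(\|\Pi g\|_\infty\le t)\ge P(|G|\le t)^n=:e^{-n\alpha(t)},$$

where $\alpha(t)\to0$ as $t\to\infty$. Let $w$ be the point of $\ker Z^\top\cap[-t,t]^n$ nearest to $\Pi g$. The distance $\|w-\Pi g\|$ is 1-Lipschitz in $g$ and vanishes with probability at least $e^{-n\alpha(t)}$. Gaussian concentration therefore gives $\mathbb E\|w-\Pi g\|^2\le2n\alpha(t)+1$. Since $\|w\|\le\|\Pi g\|$,

$$\mathbb E\{g^\top w-\sqrt p\,\|w\|\}\ge n'-\sqrt{pn'}-\sqrt{n(2n\alpha(t)+1)}\ge\delta n/4$$

for a large constant $t$. As $w$ is odd in $g$, we have $\mathbb Ee^\top w=0$. The choice $a=-\tau_0w/t$ proves the claim. Since $\Lambda_\tau(0)\le Cn$, a minimizer $r^*\le R$ exists.

*Step 2: $r^*\ge c$.* For $r>0$, the maximizer $a_r$ of $\Psi_r$ is the gradient of a convex function at $e-rg$, and is a.s. unique. Integrating by parts in $e$ and in $g$ gives $-\mathbb Eg^\top a_r=r\,\mathbb Es^\top a_r$. Hence

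$$\Lambda_\tau'(r)=r\,\mathbb Es^\top a_r-\sqrt p\,\mathbb E\|a_r\|.\tag{A.2}$$

For $r\le R$, Step 1 and Cauchy–Schwarz give $\mathbb E\|a_r\|^2\ge cr^2n$. Thus $\mathbb E\|a_r\|\ge cr^2\sqrt n$. Also $\mathbb Es^\top a_r\le C\sqrt n\,\mathbb E\|a_r\|+1$. So (A.2) is negative at a small constant $r$, and convexity gives $r^*\ge c$. The three two-sided bounds now follow, the last from $\Lambda'_\tau(r^*)=0$.

*Step 3: quadratic growth.* Put $y=e-r^*g$. By (T1), w.o.p. $\Psi_{r^*}(a^*)\ge cn$ and $\|y\|+\|s\|\le C\sqrt n$. On this event set

$$\lambda=r^*\sqrt p,\qquad u=a^*/\|a^*\|,\qquad x=y-\lambda u.$$

For $a\in A_\tau$,

$$\Delta:=\Psi_{r^*}(a^*)-\Psi_{r^*}(a)=x^\top(a^*-a)+\lambda(\|a\|-u^\top a).$$

Both terms are nonnegative, the first by optimality of $a^*$, and $\Delta\le Cn$. Write $a=ta^*+a_\perp$ with $a_\perp\perp a^*$. The second term gives $\|a_\perp\|^2\le2\sqrt n\,\Delta/\lambda\le C\Delta$. Since $x^\top a^*=\Psi_{r^*}(a^*)$, the first gives

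$$cn|1-t|\le\Delta+\|x\|\|a_\perp\|\le C\sqrt{n\Delta}.$$

Therefore $\|a-a^*\|^2\le C\Delta$, and $\theta\{V(a)-V(a^*)\}-\Delta\le C\theta^2n$. The exceptional event contributes $o(1)$ to the expectation. □

The next lemma is a Lindeberg comparison of the kind used by Han and Shen (2023).

**Lemma A.2.** *Let $k\le2$, let $A\subset([-1,1]^n)^k$ and $B'\subset B$ be compact, and let $\chi$ be continuous. For*

$$\Xi(X)=\max_{a\in A}\ \min_{v\in(B')^k}\Big\{\chi(a)-\sum_{l\le k}a_l^\top Xv_l\Big\},$$

*we have $|\mathbb E\Xi(X)-\mathbb E\Xi(\mathbf G)|\le CL^3n^{5/6}$.*

**Proof.** Partition both sets into $e^{Cn\log n}$ cells of sup-norm diameter $n^{-2}$. Keep one point per cell, and replace $\chi$ by its supremum on the cell. This changes the expectations by $O(1)$. Then use the smooth approximation

$$\lambda^{-1}\log\sum_ae^{\lambda\chi(a)}\Big(\sum_ve^{\lambda\sum_la_l^\top Xv_l}\Big)^{-1},$$

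whose error is at most $Cn\log n/\lambda$. Its third derivative in any $X_{ij}$ is bounded by $C\lambda^2L^3n^{-3/2}$. Replacing the $np$ entries one at a time costs $C\lambda^2L^3\sqrt n$. Take $\lambda=n^{1/6}$. □

We first restrict the slopes to $B$, and show later that the restriction is inactive. Let $B^\circ=B\cap\{\|v\|\le R\}$, and define

$$J(a)=\min_{v\in B}(e-Xv)^\top a=e^\top a-Ln^{-1/2}\|X^\top a\|_1,\qquad J^\circ(a)=\min_{v\in B^\circ}(e-Xv)^\top a.$$

Both functions are concave and positively homogeneous, and

$$J^\circ(a)\ge\max\{J(a),\ e^\top a-R\|X^\top a\|\}.\tag{A.3}$$

By duality, $J^*_\tau=\max_{A_\tau}J$ is the minimal check loss with slopes in $B$. Let $a_\tau$ be any maximizer. Define the gap $\eta_\tau(a)=n^{-1}\{J^*_\tau-J^\circ(a)\}_+$.

**Lemma A.3.** *W.o.p., for all $\tau,\tau'\in\mathcal T$ and $a\in A_{\tau'}$,*

$$\|a-a_\tau\|\le C\sqrt n\,\{\eta_{\tau'}(a)^{1/4}+|\tau-\tau'|^{1/4}+\omega\}.\tag{A.4}$$

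*Moreover, there are $D_n,K_n$ as in Proposition 5.1 such that (5.2) holds w.o.p. with $a_\tau$ in place of $\widehat a(\tau)$.*

**Proof.** *Step 1: optimal values.* Fix $\tau$, and suppose first that $X$ is Gaussian. Apply (T2) conditionally on $e$. The term involving $z$ costs $O(L\sqrt n)$. Writing $J_\tau^*$ as $\min_v\max_a$ gives

$$\mathbb EJ^*_\tau\ge\mathbb E\min_{0\le r\le L}\max_{A_\tau}\Psi_r-CL\sqrt n\ge\Lambda^*_\tau-n^{3/4}.$$

The last step uses (T1) on a grid in $r$ of mesh $1/n$.

Next apply (T2) to $-\max_{A_\tau}(J^\circ+\theta V)$. In the comparison problem choose $v=r^*g'/\|g'\|$, which lies in $B^\circ$ w.o.p. This gives

$$\mathbb E\max_{A_\tau}(J^\circ+\theta V)\le\mathbb E\max_{A_\tau}(\Psi_{r^*}+\theta V)+CL\sqrt n.$$

Lemma A.2 transfers both bounds to general $X$. By (T1), each maximum is within $O_\prec(\sqrt n)$ of its mean. Since $n\omega^4=n^{6/7}$, we obtain w.o.p.

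$$J^*_\tau\ge\Lambda^*_\tau-n\omega^4,\qquad\max_{A_\tau}(J^\circ+\theta V)\le\Lambda^*_\tau+\theta\,\mathbb EV(a^*)+C\theta^2n+n\omega^4.\tag{A.5}$$

*Step 2: near-maximizers are close.* Use (A.5) simultaneously for $\tau\in\mathcal T_n$ and for $\theta=0,\pm2^{-l}$ with $0\le l\le\log n$. Optimizing over $\theta$ gives, for all $a\in A_\tau$,

$$|V(a)-\mathbb EV(a^*)|\le Cn\{\eta_\tau(a)^{1/2}+\omega^2\}.\tag{A.6}$$

The midpoint of $a$ and $a_\tau$ has gap at most $\eta_\tau(a)$. Apply (A.6) with $V=\|\cdot\|^2$ to $a$, $a_\tau$ and their midpoint. The parallelogram identity gives (A.4) for $\tau=\tau'\in\mathcal T_n$.

If $t=|\tau-\tau'|/\tau_0\le1$, then $(1-t)A_{\tau'}\subset A_\tau$. By homogeneity, $|J^*_\tau-J^*_{\tau'}|\le Ctn$ and $\eta_\tau((1-t)a)\le\eta_{\tau'}(a)+Ct$. This extends (A.4) to all levels.

On $\mathcal T_n$ define $D_n(\tau)=n^{-1}\mathbb Es^\top a^*$. By (A.6), $n^{-1}s^\top a_\tau=D_n(\tau)+O(\omega^2)$.

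*Step 3: inner products.* For grid points $\tau,\tau'$ let

$$\Xi=\max_{a\in A_\tau,\ a'\in A_{\tau'}}\{J^\circ(a)+J^\circ(a')+\omega^2a^\top a'\}.$$

By (A.5), the maximizers have gaps $O(\omega^2)$. By (A.4), they are within $C\sqrt{n\omega}$ of $a_\tau$ and $a_{\tau'}$. Evaluating the objective at both pairs yields

$$n^{-1}a_\tau^\top a_{\tau'}=(\Xi-\Lambda^*_\tau-\Lambda^*_{\tau'})/(n\omega^2)+O(\omega^{1/2}).$$

By Lemma A.2 and (T1), $\Xi$ is w.o.p. within $n\omega^4$ of its expectation under Gaussian $X$. Define $K_n(\tau,\tau')$ by inserting that expectation in the fraction above. By (A.6) and Lemma A.1, $K_n(\tau,\tau)\in[c,C]$. Extend $D_n$ and $K_n$ off the grid by using the nearest grid points. □

## A.3. Proofs of Theorem 5.2 and Proposition 5.1

Leaving out one covariate goes back to El Karoui et al. (2013). The moment argument in Step 3 is in the spirit of Chatterjee (2007).

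Fix $j$ and $\tau\in\mathcal T_n$. Put $U=X_j$, $D=D_n(\tau)$, $e^t=e-tU/\sqrt n$, and

$$\Phi(y)=\max_{a\in A_\tau}\{y^\top a-Ln^{-1/2}\|X_{-j}^\top a\|_1\},\qquad F(t)=\Phi(e^t),\quad|t|\le L.$$

Then $F(t)$ is the minimal check loss over slopes in $B$ whose $j$-th coordinate is $t/\sqrt n$. Let $a(y)$ be a maximizer, chosen measurably in $(y,X_{-j})$. The function $F$ is convex, with subgradient $F'(t)=-n^{-1/2}U^\top a(e^t)$.

If $\|y-e\|\le2n^{1/4}$, the objective defining $\Phi(y)$ differs from $J$ by $O(n^{3/4})$ on $A_\tau$. So by (A.4), w.o.p. every maximizer for every such $y$ satisfies

$$\|a(y)-a_\tau\|\le C\omega\sqrt n.\tag{A.7}$$

For $|u|\le L$ let $\mathcal F_u=\sigma(e^u,X_{-j})$. Given $\mathcal F_u$, the $U_i$ are independent and bounded by $\log n$.

**Step 1: the conditional mean of the slope.** Put $\nu=u/\sqrt n$. Given $e_i^u=y$, the law of $U_i$ is reweighted by

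$$f_i(y+\nu U_i)/f_i(y)=\exp\{-\nu U_is_i(y)+O(\nu^2U_i^2)\}.$$

When $|s_i(y)|\le2\log n$, its conditional mean is therefore $-\nu s_i(y)+O(n^{-1}(\log n)^C)$. By (A.6) and (A.7),

$$\mathbb E[F'(u)|\mathcal F_u]=un^{-1}s(e^u)^\top a(e^u)+O_\prec(n^{-1/2})=uD+O_\prec(\omega).$$

Put $N(u)=F'(u)-uD$. Using also the conditional Hoeffding inequality, we get

$$\mathbb E[N(u)|\mathcal F_u]\prec\omega,\qquad N(u)\prec1.\tag{A.8}$$

**Step 2: second differences are almost measurable.** Consider the event that all maximizers, for all $y$ with $\|y-e^u\|\le n^{1/4}$, lie within $C\omega\sqrt n$ of each other. It is $\mathcal F_u$-measurable, and it holds w.o.p. by (A.7). On this event, for $|\nu|\le2L/\sqrt n$, the convex function

$$x\mapsto\Phi(e^u+\nu x)-\Phi(e^u)-\nu x^\top a(e^u)$$

is $CL\omega$-Lipschitz on $[-\log n,\log n]^n$. By (T3), the remainder $F(t)-F(u)-(t-u)F'(u)$ equals an $\mathcal F_u$-measurable variable plus $O_\prec(\omega)$.

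Fix $|t|\le L$ and define

$$\xi=F(t)-F(0)-\frac tL\{F(L)-F(0)\}-\frac D2(t^2-tL).$$

Adding an affine function to $F$ does not change $\xi$. Hence, with $\xi_u=\mathbb E[\xi|\mathcal F_u]$,

$$\xi-\xi_u\prec\omega\quad\text{for every }|u|\le L.\tag{A.9}$$

**Step 3: a moment bound.** We have

$$\xi=\int_0^tN(u)\,du-\frac tL\int_0^LN(u)\,du=\int_{-L}^Lw(u)N(u)\,du,$$

with deterministic $|w|\le2$. For even $q$, it follows that

$$\mathbb E\xi^q=\int_{-L}^Lw(u)\Big(\mathbb E\big[N(u)(\xi^{q-1}-\xi_u^{q-1})\big]+\mathbb E\big[\mathbb E\{N(u)|\mathcal F_u\}\,\xi_u^{q-1}\big]\Big)du.$$

All these variables are bounded by a power of $n$, so (A.8) and (A.9) hold in every $L^q$. By Hölder's inequality and $\|\xi_u\|_{L^q}\le\|\xi\|_{L^q}$, for any $\alpha>0$ and large $n$,

$$\|\xi\|_{L^q}^q\le n^\alpha\omega\big(\|\xi\|_{L^q}^{q-2}+\|\xi\|_{L^q}^{q-1}\big).$$

Since $q$ is arbitrary, $\xi\prec\omega^{1/2}$.

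**Step 4: uniformity and removal of the constraint.** The function $F$ is $\sqrt n\log n$-Lipschitz in $t$. By homogeneity it is w.o.p. $Cn$-Lipschitz in $\tau$. A union bound over grids gives, simultaneously for all $j$, $\tau\in\mathcal T$ and $|t|\le L$,

$$F(t)=F(0)-\ell_j(\tau)t+\tfrac12D_n(\tau)t^2+O_\prec(\omega^{1/2}).$$

Here $\ell_j(\tau)$ does not depend on $t$, and is defined off $\mathcal T_n$ by the nearest grid point.

By convexity, every subgradient of $F$ at $0$ equals $-\ell_j(\tau)+O_\prec(\omega^{1/4})$. Since $U$ is independent of $a(e)$, w.o.p. $|F'(0)|\le\log n$ for all $j$ and $\tau\in\mathcal T_n$. Thus $|\ell_j|/D_n=o(L)$. Every minimizer of $F$ on $[-L,L]$ therefore equals $\ell_j(\tau)/D_n(\tau)+O_\prec(\omega^{1/4})$.

It follows that all constrained minimizers have slopes in the interior of $B$. By convexity, they are exactly the unconstrained minimizers. By duality, every $\widehat a(\tau)$ then maximizes $J$, so Lemma A.3 proves Proposition 5.1.

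The same argument for the design $X_{-j}$ shows that $\widehat a^{(j)}(\tau)$ is a maximizer in $\Phi(e)$. Hence $-S_j(\tau)$ is a subgradient of $F$ at $0$. As $\omega^{1/4}=n^{-1/112}$, Theorem 5.2 follows. □

# APPENDIX B: Proofs for Process Convergence

## B.1. Proof of Theorem 2.1

By Proposition 5.1, $D_n$ and $K_n$ are bounded and asymptotically equicontinuous, with $D_n(\tau)$ and $K_n(\tau,\tau)$ bounded below. This proves (i).

Let $\widetilde a(\tau)$ be the rank scores with all $k$ selected columns deleted. As in Section A.3, they maximize an objective within $O(n^{3/4})$ of $J$. So they lie within $C\omega\sqrt n$ of $a_\tau$.

Let $\tau^\flat$ be the point nearest to $\tau$ in a uniform grid of mesh $\omega^4$. For a selected $j$, the vector $\widehat a^{(j)}(\tau)-\widetilde a(\tau^\flat)$ is independent of $X_j$, and w.o.p. has norm $O(\omega\sqrt n)$. A sub-Gaussian union bound over $\mathcal T_n$, together with Step 4 above, gives uniformly on $\mathcal T$

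$$\sqrt n\,\widehat\beta_j(\tau)=\frac{X_j^\top\widetilde a(\tau^\flat)}{\sqrt n\,D_n(\tau)}+o_P(1).\tag{B.1}$$

Condition on $e$ and the remaining columns. On the coarse grid, the increments of $n^{-1/2}X_j^\top\widetilde a(\tau)$ are sub-Gaussian with parameter $C|\tau-\tau'|^{1/4}$. Dudley's entropy bound gives asymptotic equicontinuity.

Since $|\widetilde a_i|\le1$, Lyapunov's theorem gives finite-dimensional convergence. The covariances follow from (5.2), and different columns are conditionally independent. □

## B.2. Proof of Proposition 3.1

Put $\sigma=r/b$. For given $(\tau,r,\sigma)$, the equation $\mathbb E[\psi|W=w]=0$ determines $\mu(w)$. On compact parameter sets, $\mu(w)$ is bounded and $P(I|W=w)$ is bounded below, uniformly in $w$. By the implicit function theorem, $\mu(w)$ is $C^1$ in the parameters, with uniformly bounded derivatives. By dominated convergence, $\mu$ and $\psi$ are $C^1$ as elements of $L^2$.

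Let $a$ range over random variables in $[\tau-1,\tau]$ with $\mathbb E[a|W]=0$, and set

$$\mathcal L(r,\sigma)=\max_a\mathbb E\Big[a(\varepsilon-rG)-\frac{ra^2}{2\sigma}\Big]-\frac{\kappa r\sigma}2.$$

The maximizer is $\psi$. Since $\mathbb E[\psi G]=-\sigma P(I)$, the derivatives

$$\partial_r\mathcal L=-\mathbb E\Big[\psi G+\frac{\psi^2}{2\sigma}\Big]-\frac{\kappa\sigma}2,\qquad\partial_\sigma\mathcal L=\frac r2\Big(\frac{\mathbb E\psi^2}{\sigma^2}-\kappa\Big)$$

vanish exactly at solutions of (3.1). Let a tilde denote centering conditionally on $W$ and $I$. Differentiating again gives

$$\partial_r^2\mathcal L=\sigma r^{-3}\,\mathbb E[\widetilde\varepsilon^{\,2}\mathbf 1_I]>0,\qquad\partial_\sigma^2\mathcal L=r\sigma^{-3}\big(\mathbb E[\widetilde\psi^{\,2}\mathbf 1_I]-\mathbb E\psi^2\big)<0.$$

So there is at most one critical point. Its Hessian has negative determinant, and hence it is $C^1$ in $\tau$.

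For existence, consider the convex function

$$\ell(r)=\sup_\sigma\mathcal L(r,\sigma)=\max_a\{\mathbb E[a(\varepsilon-rG)]-r\sqrt\kappa\,\|a\|_{L^2}\}.$$

Testing with a small multiple of $-G$ truncated at a high level gives $\ell(r)\ge cr$, because $\kappa<1$. As $r\downarrow0$, the maximizers converge in $L^2$ to $a_0=\tau-\mathbf 1\{\varepsilon\le h(W;\tau)\}$. This follows from the identity

$$\mathbb E[(a_0-a)\varepsilon]=\mathbb E\big[|a_0-a|\,|\varepsilon-h(W;\tau)|\big].$$

Thus $\ell'(0+)=-\sqrt\kappa\,\|a_0\|_{L^2}<0$, and $\ell$ has a minimizer $r>0$. There $\ell(r)>0$, while $\mathcal L$ tends to $0$ as $\sigma\to0$ and to $-\infty$ as $\sigma\to\infty$. The maximizing $\sigma$ is therefore interior, and $(r,\sigma)$ is a critical point.

On the two events where clipping occurs, $\varphi_\tau$ equals $\tau/\|\psi_\tau\|_{L^2}$ and $(\tau-1)/\|\psi_\tau\|_{L^2}$. The ratio of these values has nonzero derivative, so $\dot\varphi_\tau\neq0$.

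Finally, $\partial_G\varphi_\tau=-\kappa^{-1/2}\mathbf 1_{I_\tau}$. Let $I'_{\tau'}$ be the event $I_{\tau'}$ evaluated at $G'$. Gaussian integration by parts gives

$$T'_{\tau\tau'}(\varrho)=\kappa^{-1}P(I_\tau\cap I'_{\tau'})\in(0,1),\qquad0\le\varrho<1.\tag{B.2}$$

Cauchy–Schwarz gives $T_{\tau\tau'}(1)\le1$. Also $T_{\tau\tau'}(0)\ge0$, because each $\mathbb E[\varphi_\tau|W,\varepsilon]$ is increasing in $\varepsilon$ and centered given $W$. The claims about the fixed point follow. □

## B.3. Proof of Theorem 3.2

Conditionally on $(W_i)$, (A1)–(A3) hold for large $n$. By Theorem 2.1 and a subsequence argument, it suffices to show that $H_n(\tau,\tau')\to H(\tau,\tau')$ in probability. Since $H_n$ does not depend on the law of $X$, take $X$ Gaussian. We drop the subscript $\tau$ where possible. Let $\boldsymbol\psi$ be the vector with entries $\psi(W_i,e_i,g_i)$.

**Step 1: an upper bound on $J^*_\tau$.** By (B2), $\sum_i\mu(W_i)a_i=o_P(n)$ uniformly on $A_\tau$. Also $\|a\|\ge\boldsymbol\psi^\top a/\|\boldsymbol\psi\|$, and $r\sqrt p/\|\boldsymbol\psi\|\to b$. Hence

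$$\max_{A_\tau}\Psi_r\le\max_{a\in[\tau-1,\tau]^n}\sum_i\{e_i-\mu(W_i)-rg_i-b\boldsymbol\psi_i\}a_i+o_P(n).$$

The right side is maximized at $a=\boldsymbol\psi$. By (3.1), its value is $n\mathbb E[\varepsilon\psi]+o_P(n)$. Now (T1) and (A.5) give

$$J_\tau^*\le n\mathbb E[\varepsilon\psi]+o_P(n).\tag{B.3}$$

**Step 2: $\boldsymbol\psi$ is close to $A_\tau$.** By duality,

$$\tfrac12\operatorname{dist}^2(\boldsymbol\psi,A_\tau)=\sup_{w\in\operatorname{col}Z}\sum_i\ \min_{\tau-1\le x\le\tau}\{\tfrac12(x-\boldsymbol\psi_i)^2+w_ix\}.$$

Each minimum is at most $\min\{w_i\boldsymbol\psi_i,\ \frac12-\tau_0|w_i|\}$. It is therefore at most $\boldsymbol\psi_iw_i\mathbf 1\{|w_i|\le1/(2\tau_0)\}$.

The truncation of $w_i$ is a difference of two bounded monotone functions. So the truncated vectors have empirical $L^2$ covering numbers at most $(C/t)^{Cm}$ at radius $t$. Given $(W_i)$, the $\boldsymbol\psi_i$ are independent, bounded and centered. Dudley's bound gives

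$$\mathbb E\operatorname{dist}^2(\boldsymbol\psi,A_\tau)\le C\sqrt{mn}=o(n).\tag{B.4}$$

**Step 3: approximate rank scores.** We use approximate message passing as a proof device, following Donoho and Montanari (2016). Start from $a^{-1}=0$ and a deterministic $v^0$ of norm $r$, and iterate

$$\zeta^t=Xv^t-ba^{t-1},\qquad a_i^t=\psi(W_i,e_i,\zeta_i^t/r),\qquad v^{t+1}=v^t+\frac bpX^\top a^t.$$

Run this at two levels $\tau\ne\tau'$, with orthogonal starting vectors. The memory terms are the Onsager corrections, because $P(I)=\kappa$.

The state evolution theorem for Lipschitz matrix-valued iterations (Javanmard and Montanari, 2013; Gerbelot and Berthier, 2023) gives the following, for any fixed number of steps.

* Any $O(n^{-1/2})$-Lipschitz function of the vectors $\zeta^t_\tau/r_\tau$, at the two levels, is within $o_P(1)$ of its expectation when the rows are replaced by i.i.d. copies of a centered Gaussian array $(G_\tau^t)$. Here $(W_i,e_i)$ are held fixed.
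* $\langle v_\tau^t,v_{\tau'}^{t'}\rangle\to r_\tau r_{\tau'}\mathbb E[G_\tau^tG_{\tau'}^{t'}]$ in probability.
* Each $G_\tau^t$ has variance one, each $G_\tau^0$ is uncorrelated with the other variables, and $\mathbb E[G_\tau^{t+1}G_{\tau'}^{t'+1}]=T_{\tau\tau'}(\mathbb E[G_\tau^tG_{\tau'}^{t'}])$.

The formulas in the last two items also hold with equal levels. By Proposition 3.1, as $t\to\infty$,

$$\mathbb E[G^t_\tau G^{t+1}_\tau]\to1,\qquad\mathbb E[G_\tau^tG_{\tau'}^t]\to\varrho(\tau,\tau').$$

Take limits in probability, first in $n$ and then in $t$. We have

$$n^{-1}\|X^\top a^t\|=\frac p{nb}\|v^{t+1}-v^t\|\to0,\qquad n^{-1}e^\top a^t\to\mathbb E[\varepsilon\psi].$$

By (B.4) and state evolution, projecting $a^t$ onto $A_\tau$ moves it by $o_P(\sqrt n)$. Since $\|X\|_{\rm op}=O_P(\sqrt n)$, (A.3) and (B.3) show that the gap of the projected vector tends to zero. Thus (A.4) gives $n^{-1/2}\|a^t-\widehat a(\tau)\|\to0$. Consequently, for any square-integrable $\chi$,

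$$\frac{\widehat a(\tau)^\top\widehat a(\tau')}n\to\frac{\kappa r_\tau r_{\tau'}}{b_\tau b_{\tau'}}\varrho(\tau,\tau'),\qquad\frac1n\sum_i\chi(W_i,e_i)\widehat a_i(\tau)\to\mathbb E[\chi\psi_\tau].\tag{B.5}$$

Taking $\chi=s(\varepsilon|W)$ and integrating by parts gives $D_n(\tau)\to\kappa/b_\tau$. Together with (5.2), this proves (3.2). □

## B.4. Proof of Theorem 3.3

Let $G,G'$ have correlation $\varrho$. The variables

$$S=\varepsilon-\mu_\tau(W)-r_\tau(G+G')/2,\qquad\Delta=(G-G')/2$$

are independent, and $\mathbb E|\Delta|=\sqrt{(1-\varrho)/\pi}$. The density of $S$ is Lipschitz, uniformly in $\tau$ and $\varrho\ge0$.

Suppose $2r_\tau|\Delta|<b_\tau$, which fails with exponentially small probability as $\varrho\uparrow1$. Then exactly one of $I_\tau,I'_\tau$ occurs if and only if $S$ is within $r_\tau|\Delta|$ of $(\tau-1)b_\tau$ or $\tau b_\tau$. By symmetry,

$$P(I_\tau\setminus I'_\tau)\sim r_\tau q_\tau\sqrt{(1-\varrho)/\pi}.$$

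By (B.2), $1-T'_{\tau\tau}(\varrho)=\kappa^{-1}P(I_\tau\setminus I_\tau')$. Also $T_{\tau\tau}(1)=1$. Integrating gives, uniformly in $\tau$,

$$T_{\tau\tau}(\varrho)-\varrho\sim\frac{2r_\tau q_\tau}{3\kappa\sqrt\pi}(1-\varrho)^{3/2}\quad\text{as }\varrho\uparrow1.\tag{B.6}$$

Let $P_\varrho$ be the Gaussian noise operator acting on $G$. It is a self-adjoint contraction on $L^2$, and $T_{\tau'\tau''}(\varrho)=\langle\varphi_{\tau'},P_\varrho\varphi_{\tau''}\rangle$. At $\varrho=\varrho(\tau',\tau'')$, polarization gives

$$\{T_{\tau'\tau'}(\varrho)-\varrho\}+\{T_{\tau''\tau''}(\varrho)-\varrho\}=\langle\varphi_{\tau'}-\varphi_{\tau''},P_\varrho(\varphi_{\tau'}-\varphi_{\tau''})\rangle.$$

The right side is $O(|\tau'-\tau''|^2)$. Each term on the left is positive and decreasing on $[0,1)$, so (B.6) forces $\varrho\to1$. Then $P_\varrho$ tends strongly to the identity, and the right side is asymptotic to $\|\dot\varphi_\tau\|^2_{L^2}|\tau'-\tau''|^2$. Solve for $1-\varrho$ using (B.6), and substitute in

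$$\mathbb E\{\mathbb G(\tau')-\mathbb G(\tau'')\}^2=\kappa^{-1}\{(r_{\tau'}-r_{\tau''})^2+2r_{\tau'}r_{\tau''}(1-\varrho)\}.$$

This proves (3.3), and with it convergence of the rescaled covariances. Kolmogorov's criterion gives Hölder continuity and tightness. □

## B.5. Proofs of Corollaries 4.1–4.3

**Proof of Corollary 4.1.** The added coefficients are zero. Along subsequences, Theorem 2.1 shows that the $N+1$ scaled maximal errors converge to i.i.d. copies of $\sup|\mathbb G|$. This variable has no atoms, since $\mathbb G$ is a continuous Gaussian process with variance bounded below. The limiting rank of the first error is therefore uniform. □

**Proof of Corollary 4.2.** Put $\phi=d(F(\varepsilon|W))$. By (B1), $\phi$ and its first two derivatives in $\varepsilon$ are bounded. The conditional density of $\varepsilon+\theta\phi$ is positive and $C^1$ in $\theta$ near zero, with continuous Fisher information. The model is thus differentiable in quadratic mean, with score $\chi=\phi s-\partial_\varepsilon\phi$.

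The log likelihood ratio is $n^{-1/2}\sum_iX_{i1}\chi(W_i,e_i)-\frac12\mathbb E\chi^2+o_P(1)$. By the conditional Lindeberg theorem, it converges jointly with (B.1). By (B.5), the limiting covariance is

$$\frac{b_\tau}\kappa\mathbb E[\chi\psi_\tau]=\frac{b_\tau}\kappa\mathbb E[\phi\,\partial_\varepsilon\psi_\tau]=\mathbb E[\phi\,|\,I_\tau].$$

Le Cam's third lemma gives the result. □

**Proof of Corollary 4.3.** Take $\beta=0$. Consider the vectors $(S_j(\tau),S_j(\tau'),n^{-1/2}\mathbf 1^\top X_j)$. They have bounded moments of all orders. By the argument of Section B.1, any two of them are asymptotically independent and Gaussian. The third coordinate is uncorrelated with the others, since $\mathbf 1^\top\widehat a^{(j)}=0$. Theorem 5.2 and Chebyshev's inequality now give, in probability,

$$\widehat\beta(\tau)^\top\widehat\beta(\tau')\to\kappa H(\tau,\tau'),\qquad n^{-1}\mathbf 1^\top X\widehat\beta(\tau)\to0.$$

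Also $\|\widehat\beta(\tau)\|_\infty\to0$. Lyapunov's theorem, conditionally on the data, gives the finite-dimensional limit $\sqrt\kappa\,\mathbb G$ for $x_0^\top\widehat\beta$.

It remains to treat the intercept. The minimal average check loss is concave in $\tau$, and the mean residual is a supergradient. By duality and (B.5), applied on a slightly larger interval, this minimum converges to $\mathbb E[\varepsilon\psi_\tau]$. That is the critical value of $\mathcal L$. By the envelope theorem, its derivative in $\tau$ is

$$\mathbb E[\varepsilon-\mu_\tau-r_\tau G-b_\tau\psi_\tau]=\mathbb E\varepsilon-\mu_\tau.$$

Supergradients converge at points where the limit is differentiable. Hence $\widehat\gamma(\tau)\to\mu_\tau$.

The limiting increment from $\tau$ to $\tau+t$ is therefore Gaussian, with mean $O(t)$ and standard deviation of order $t^{2/3}$. This gives the crossing probability. □
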